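\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\PP{\mathbb P}
\def\X{\mathfrak X}\def\B{\mathfrak B}\def\tw{\mathfrak t}
\def\cX{\mathcal X}\def\cZ{\mathcal Z}\def\cH{\mathcal H}\def\cC{\mathcal C}
\def\cO{\mathcal O}\def\cA{\mathcal A}\def\cG{\mathcal G}\def\M{\mathcal M}
\def\vir{\mathrm{vir}}\def\ev{\mathrm{ev}}\def\Hom{\mathrm{Hom}}\def\rk{\mathrm{rk}\,}
\def\db{\overline\partial}\def\re{\mathrm{Re}\,}\def\im{\mathrm{Im}\,}

\title{\bf Gromov--Taubes and Ruan--Tian Invariants of Families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Taubes' Gromov invariant [T] is an integer count of embedded holomorphic curves in a closed symplectic four-manifold. Ionel and Parker [IP] proved that it is a universal combination of the rational invariants of Ruan and Tian [RT]. The latter are also defined for families of manifolds ([BL], [LO]), where they give characteristic classes of symplectic fibrations. Taubes' definition does not extend in this way: curves of negative index appear in special fibers, and their multiples contribute in every genus. The lack of a family Gromov--Taubes invariant is noted in [U2].

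Here we construct this invariant and extend the Ionel--Parker theorem to it (Theorem \ref{main}). We allow any family of closed symplectic four-manifolds, over a base of any dimension, whose symplectic class extends to the total space. For every curve class $A$ we define an integral homology class $Gr_A$. It is a universal combination of the family Ruan--Tian invariants in the genus of embedded curves. Conversely, an explicit formula recovers the family Ruan--Tian invariants of {\em every} genus from the $Gr_A$. Thus, even in families, curves with double points carry no further information. Over a point, the first statement becomes the theorem of [IP] on Taubes' invariant.

The main step replaces the symplectic family by a holomorphic family of open complex surfaces. Usher [U1] made almost complex structures integrable near a single curve, and the idea of letting the target depend on the curve through extra parameters is Pardon's [P]. We then apply Pardon's theorem relating stable maps and stable pairs to the canonical bundles of these surfaces. This follows Kool and Thomas [KT] and Kool [K], who related that correspondence to Taubes' work for irreducible classes on a projective surface.

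We do not treat descendant insertions, and we do not compare $Gr_A$ with the family Seiberg--Witten invariants.

\section{Gromov Invariants of Families}

Let $\X\to P$ be a smooth bundle over a closed connected oriented $k$-manifold, whose fibers $(X_y,\omega_y)$ are closed symplectic four-manifolds. We assume that it is {\em polarized}: some class $[\omega]\in H^2(\X;\R)$ restricts to every $[\omega_y]$. This holds for Hamiltonian fibrations, and for all bundles with structure group $\mathrm{Symp}(X,\omega)$ if $b_1(X)=0$. Choose tame almost complex structures $J=\{J_y\}$, and write $\kappa$ and $c_2$ for the vertical canonical and second Chern classes. Approximating $[\omega]$ by a rational class gives a line bundle $\mathcal L$ on $\X$ with positive degree on every curve that is holomorphic for a structure $C^0$-close to $J$.

Let $\B\to P$ be the bundle with fibers $\mathrm{Map}(X_y,\C\PP^\infty)$. A family of 2-cycles in the fibers of $\X$ has a Poincar\'e dual line bundle, so its parameter space maps to $\B$. The components $\B_A$ correspond to monodromy orbits $A$ in $H_2(X;\Z)$. Put
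$$
d_A=\tfrac12(A^2-\kappa\cdot A),\qquad g_A=1+\tfrac12(A^2+\kappa\cdot A).
$$
Write $\B^r$ for the $r$-fold fiber product over $P$, and $L_1,\dots,L_r$ for the universal line bundles on $\B^r\times_P\X$. The {\em tautological classes} on $\B^r$ are the fiber integrals of monomials in $c_1(L_i)$, $\kappa$ and $c_2$. Those of degree zero are the numbers $A_i\cdot A_j$, $\kappa\cdot A_i$, $\kappa^2$ and $c_2$. Define
$$
m:\B^r\to\B,\qquad (L_1,\dots,L_r)\mapsto L_1\otimes L_2^{2}\otimes\dots\otimes L_r^{r}.
$$
A {\em decomposition} $\lambda=(A_1,\dots,A_r)$ of $A$ is a component of $\B^r$ with $A_r\neq0$ that maps into $\B_A$; thus $A=\sum iA_i$. Homology classes on $\B$ have a product $\times_P$, obtained by intersecting the cross product with the diagonal of $P$. Coefficients are rational unless we say otherwise, and compact sets are given \v Cech (co)homology.

Consider stable maps $f:C\to X_y$ in class $A$, with $C$ possibly disconnected, no connected component contracted, and $\chi(\cO_C)=-d-\kappa\cdot A$. The virtual class of their moduli space pushes forward to the Ruan--Tian invariant
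$$
RT_{A,d}\in H_{2d+k}(\B_A).
$$
An immersed curve of this type has $\delta=d_A-d$ double points. The sum of the $RT_{A,d}$ is the exponential of the corresponding sum for connected curves. When $P$ is a point, evaluating on $d$ point constraints gives the Ruan--Tian series of [IP], with exponential generating functions.

We use the virtual class of [AMS] and [HS], which is compared with [RT] in [H]. For connected curves it is constructed in two steps.

\begin{enumerate}
\item {\em Framing.} A high power of $\omega_C\otimes f^*\mathcal L^3$ embeds $C$ in a projective space. The embedded curves lie in a smooth quasi-projective variety $\cG$, which is smooth over the stack of nodal curves. Let $\Hom$ be the space of pairs consisting of $C\in\cG$ and a holomorphic map defined on $C$. The condition that the embedding come from a unitary frame is the vanishing of a continuous section. It cuts each fiber over the moduli space transversally, in one orbit of a compact group $G$.
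\item {\em Thickening.} Near a given compact subset of $\Hom$, choose a finite-dimensional family of inhomogeneous terms $\nu_e$, with $\nu_0=0$, for which the linearization of $\db_Jf=\nu_e$ in $(f,e)$ is onto. By the gluing theorem, the solutions form an oriented topological manifold $\mathcal T$, submersive over $\cG$ and over any parameters. The virtual class of $\Hom$ is the localized Euler class of the section $e$. Any two thickenings give the same class, as one sees by using $\nu_e+\nu'_{e'}$.
\end{enumerate}
One carries out the second step $G$-equivariantly, imposes the framing condition, and divides by $G$.

\section{Holomorphic Models}

Fix an area bound $\Lambda$ and a small $\epsilon>0$. An {\em $\epsilon$-cycle} is a sum $C=\sum m_jC_j$ of curves in one fiber $X_y$, with $m_j>0$ and $\omega(C)\le\Lambda$, in which each $C_j$ is holomorphic for some smooth structure within $\sqrt\epsilon$ of $J_y$ in $C^0$. We topologize these by convergence of currents and of supports. The adjunction formula bounds the genus of $C_j$. Hence, by Gromov compactness [IS], $\epsilon$-cycles subconverge to $J$-holomorphic cycles as $\epsilon\to0$.

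We first make $J$ integrable near any given $\epsilon$-cycle. After an approximation, we may take $\X\to P$, $J$, and a fiberwise Hermitian metric to be real-analytic. Multiply all lengths by $1/\epsilon$.

Cover $P$ by very small open sets, each meeting at most $n_0$ others, with $n_0$ depending only on $P$. Over a neighborhood of the closure of each set, choose finitely many analytic, fiberwise nearly isometric charts whose centers form a net in each fiber. Take the spacing to be a large constant depending on $n_0$, and choose the nets one at a time. We can then arrange that the resulting bundles $\mathbb B_a\to\overline P_a$ of closed balls of radius 2, $a=1,\dots,N$, are pairwise disjoint. Let $\Phi_a\geq0$ be a fixed bump function of the fiber coordinate, supported in the ball and equal to 1 on the concentric unit ball, and cut it off smoothly outside $\overline P_a$.

Choose continuous functions $\rho_a:P\to[-1,1]$, depending only on $P_a$ and equal to $-1$ outside $P_a$, such that the sets $\{\rho_a=1\}$ cover $P$. For an $\epsilon$-cycle $C\subset X_y$ put
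$$
h_a=\min\big(\rho_a(y),\ \mathrm{dist}(C,\mathbb B_a\cap X_y)-1\big),\quad
t_a(C)=\max(h_a,0),\quad t'_a(C)=\max(-h_a,0).
$$
Then $t_at'_a=0$, and $t'_a=1$ if $C$ meets $\mathbb B_a$ or if $y\notin P_a$. The next lemma is a quantitative form of the Gromov--Landweber theorem on complex structures on open four-manifolds [La].

\begin{lemma}\label{integrable}
There is a constant $R$ such that the following hold for all small $\epsilon$.

(a) If $C\subset X_y$ is an $\epsilon$-cycle and $t=t(C)$, then each point of $X_y$ is within distance $R$ of a ball $\mathbb B_a\cap X_y$ with $t_a=1$.

(b) On a neighborhood of the set of $(y,t)\in P\times[0,1]^N$ with this property, there is a smooth family of almost complex structures $J_{y,t}=J_y+O(\epsilon)$. Given a set $I$ of indices, restrict to the parameters with $t_a=0$ for $a\in I$ and $y\in P_a$ for $a\notin I$. Then, outside $\bigcup_{a\notin I}\mathbb B_a$, the structure $J_{y,t}(x)$ is integrable and is real-analytic in $(y,t,x)$.
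\end{lemma}

\begin{proof}
(a) In the original metric, let $\mathsf a(r)$ be the area of $C$ in a coordinate ball of radius $r$. The curve is calibrated by the constant symplectic form up to an error $O(\sqrt\epsilon+r)$. Stokes' theorem and the coarea formula therefore give
$$
\mathsf a(r)\le\big(1+c(\sqrt\epsilon+r)\big)\,\tfrac r2\,\mathsf a'(r),
$$
and so $\mathsf a(r)\le c\Lambda r^{2-c\sqrt\epsilon}$. Since $\epsilon^{\sqrt\epsilon}\to1$, a rescaled ball of radius $R$ contains rescaled area at most $c\Lambda R^2$. The usual lower bound on area in unit balls centered on $C$ shows that at most $c\Lambda R^2$ of the $\mathbb B_a$ in this ball come within distance 2 of $C$. At least $c^{-1}R^4$ of them have $\rho_a(y)=1$. It suffices to take $R$ large.

(b) Nearby structures correspond to forms $\mu\in\Omega^{0,1}(T^{1,0}X_y)$. Integrability is the vanishing of the form $\mathcal N(\mu)\in\Omega^{0,2}(T^{1,0}X_y)$ given by
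$$
\mathcal N(\mu)(v,w)=(\pi^{1,0}-\mu\pi^{0,1})[v+\mu v,\,w+\mu w].
$$
Set $\Phi=\sum t_a\Phi_a$. We take $\mu=\db^*\beta$, where $\beta\in\Omega^{0,2}(T^{1,0}X_y)$ solves
\begin{equation}\label{schr}
\mathcal N(\db^*\beta)+\Phi\beta=0 .
\end{equation}
Because $\beta$ has top degree, $\mathcal N(\db^*\beta)=\frac12\nabla^*\nabla\beta+Q(\beta)$. In the rescaled metric, $Q:C^{2,\alpha}\to C^{\alpha}$ has $Q(0)=O(\epsilon)$ and Lipschitz constant $O(\epsilon+\|\beta\|)$.

The operator $\frac12\nabla^*\nabla+\Phi$ has index zero, and we claim that its inverse is bounded independently of $\epsilon$, $y$ and $t$. Otherwise Schauder estimates, applied around maximum points, produce a solution of $\frac12\nabla^*\nabla\beta+\Phi\beta=0$ on $\R^4$ such that $|\beta|$ attains its maximum 1. Here $\Phi\ge0$, and $\Phi\not\equiv0$ by the property in (a). Then $|\beta|^2$ is subharmonic, hence constant, and this forces $\Phi\equiv0$, a contradiction.

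The contraction principle now gives a unique small solution of (\ref{schr}). It is smooth and of size $O(\epsilon)$, and the resulting structure is integrable wherever $\Phi=0$.

To prove analyticity at $(y_0,t_0,x_0)$, trivialize $\X$ near $y_0$ using the given charts near the disjoint balls $\mathbb B_a$, $a\notin I$, and an analytic chart near $x_0$. Such a trivialization can be chosen analytic in $y$ with values in H\"older spaces: patch analytic trivializations inside a Euclidean space by a partition of unity on $X_{y_0}$, and project to the fibers. Compose with $x\mapsto x+\chi(x)v$, where $\chi$ is a cutoff function equal to 1 near $x_0$. The $\Phi_a$ are now independent of $(y,v)$, and the other coefficients of (\ref{schr}) are analytic in $(y,v)$. By the implicit function theorem the solution is analytic in $(y,t,v)$. Evaluating at $x_0$ finishes the proof.
\end{proof}

The parameters $t_a$ must vanish exactly when the curve approaches $\mathbb B_a$, so Lemma \ref{integrable} leads to a family over a singular base. Two lemmas from Stein theory will remove the singularities. Embed $P$ analytically in a Euclidean space and let $P_\C$ be its complexification. The base $B$ will always be a locally closed analytic subset of some $P_\C\times\C^n$, with real locus $B_\R$.

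\begin{lemma}\label{param}
Let $W\to B$ be a holomorphic map of complex spaces, and let $S\subset W$ be a compact set lying over $B_\R$. There is a continuous map $p':S\to\R^l$ whose graph

(a) has a basis of Stein neighborhoods in $W\times\C^l$, and

(b) lies in a locally closed Stein subspace $W'\subset W\times\C^l$ that projects isomorphically onto a closed subspace of $B\times\C^l$.
\end{lemma}

\begin{proof}
The set $S$ has finite dimension, so we can take $p'$ injective. Identify $S$ with the graph, and write $b$ for the projection to $B\times\C^l$. Then $b$ embeds $S$ in the real locus. Cover $S$ by open sets $U_j$ with holomorphic embeddings $w_j$ into Euclidean spaces. Choose a partition of unity $\chi_j$ near $b(S)$, and a small compact neighborhood $\overline U$ of $S$ on which $\chi_j(\re b)$ is supported in $U_j$. Let $w_j^0$ be smooth approximations to $w_j\circ(b|_S)^{-1}$, and let $\psi\ge0$ be smooth with zero set $b(S)$. Consider
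$$
\rho=\sum_j\chi_j(\re b)\,|w_j-w_j^0(\re b)|^2+c'\psi(\re b)+c''|\im b|^2 .
$$
For good approximations there is a $c>0$ such that the first term is less than $c$ on $S$ and greater than $2c$ on $\partial U\cap b^{-1}b(S)$. This term is strictly plurisubharmonic along the fibers of $b$. So for $c''\gg c'\gg0$, the function $\rho$ is strictly plurisubharmonic and exceeds $c$ on $\partial U$. By Narasimhan's theorem $\{\rho<c\}$ is Stein. This proves (a) for any injective $p'$.

Now embed such a neighborhood properly by a map $h$ into $\C^{l'}$, and append $(\re h,\im h)$ to $p'$. If $(x,x')\in\C^{2l'}$ are the new coordinates, then $W'=\{x+ix'=h\}$ satisfies (b).
\end{proof}

We call this {\em adding parameters}. It does not change an intersection number supported on $S$, provided that we also impose the condition that the new coordinates equal a continuous extension of $p'$.

\begin{lemma}\label{extend}
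Let $B_0$ be a closed subspace of a Stein manifold $B$. Let $\cX_0\to B_0$ be a smooth morphism whose total space is a union of two Stein open sets. Then any compact subset of $\cX_0$ has a neighborhood that is the restriction of a holomorphic submersion $\cX\to B$.
\end{lemma}

\begin{proof}
Let $U$ be one of the two sets, embedded as a closed subspace of $B_0\times\C^n$ with ideal $\mathcal I$. The vector bundle $\mathcal I/\mathcal I^2$ extends to a bundle $V^\vee$ on a Stein neighborhood of $U$ in $B\times\C^n$. By Theorem B, the map $V^\vee\to\mathcal I/\mathcal I^2$ lifts to $\mathcal I$, and then to a section of $V$. Near $U$, its zero set $\tilde U$ is submersive over $B$ and restricts to $U$. Construct $\tilde U'$ from the second set $U'$ in the same way.

The intersection $U\cap U'$ is Stein, so it has a Stein neighborhood in $\tilde U$ by Siu's theorem [Siu]. Extend the coordinates of $U'$ to this neighborhood, and compose with a fiberwise holomorphic retraction onto $\tilde U'$. This gives a map to $\tilde U'$ over $B$ that is an isomorphism near $U\cap U'$. Glue along it, shrinking around the compact set to make the result Hausdorff.
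\end{proof}

\begin{prop}\label{model}
For small $\epsilon$ there exist

(i) an open set $B\subset P_\C\times\C^n$, and a smooth family of almost complex structures $J_b$ on $X_y$, for $b=(y,x)\in B_\R$, with $|J_b-J_y|<\sqrt\epsilon$;

(ii) a continuous map $p$ from the space of $\epsilon$-cycles to $\R^n$, with $(y,p(C))$ always in a fixed compact subset of $B_\R$;

(iii) a holomorphic submersion $\cX\to B$ whose restriction to $B_\R$ is identified, fiberwise holomorphically, with an open subset of the family $(X_y,J_b)$.

\noindent This open subset contains every cycle in the compact set
$$
S=\{(b,C)\ |\ C\mbox{ is }J_b\mbox{-holomorphic},\ \omega(C)\le\Lambda,\ b=(y,p(C))\}.
$$
\end{prop}

\begin{proof}
Start with $p=(t,t')$ and $J_b=J_{y,t}$. Then $S$ is compact by Gromov compactness. Let
$$
B_0=\{(y,t,t')\ |\ t_at'_a=0\mbox{ for all }a\}.
$$
Over the real points of $B_0$ near the image of $p$, consider the open set on which, for each $a$, either $t'_a\ne0$, or $y\in P_a$ and $x\notin\mathbb B_a$. It contains the union $\mathcal K$ of the cycles in $S$. By Lemma \ref{integrable}(b) and the analytic Frobenius theorem, it has fiberwise holomorphic charts that are real-analytic in the parameters. Their transition maps extend to complex values of the parameters. Near $\mathcal K$ they define a smooth morphism $\cX_0\to B_0$.

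Apply Lemma \ref{param} to $S$, viewed in the Douady space of compact divisors in the fibers of $\cX_0$. Extend $p'$ boundedly to all $\epsilon$-cycles and append it to $p$. The universal curve $\cC\to W'$ is now a closed subspace of the enlarged family $\cX_0$. Since $W'$ is Stein and the fibers are curves, $H^2(\cC,\cO)=0$. Thus $\mathcal L$ has a holomorphic structure on $\cC$, and it is relatively ample. After shrinking $W'$ we obtain $\cC\subset W'\times\PP^c$.

A general hypersurface of high degree contains no component of any fiber, by a dimension count. It cuts out a divisor $D\subset\cC$ that is finite over $W'$ and whose complement is affine over $W'$. So $D$ and $\cC\setminus D$ are Stein, and by [Siu] they have Stein neighborhoods in $\cX_0$. These cover $\mathcal K$, and Lemma \ref{extend} provides $\cX\to B$.

Finally, extend the map from the real part of $\cX_0$ to $\X$ smoothly over $\cX|_{B_\R}$. Near $\mathcal K$ it is a fiberwise open embedding. Transport the complex structures by this map, and interpolate to $J_{y,t}$ away from $\mathcal K$. This does not change $J_b$ over $B_0$, where $p$ takes its values, so $S$ is unchanged. Shrinking $B$ and $\cX$ gives (i)--(iii).
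\end{proof}

We call these data a {\em model}. After shrinking, $\cX$ maps continuously to $\X$, so its compact curves have classes $A$. Let $\cZ$ be the space of compact holomorphic 1-cycles of area at most $\Lambda$ in the fibers of $\cX\to B$. Extend $p$ continuously to $\cZ$. The equations $\im b=0$ and $\re x=p(C)$ cut out $S$, and pulling back Thom classes gives an integral class
$$
\alpha\in H^{k+2n}_S(\cZ).
$$
Capping with $\alpha$ and pushing forward along $S\to\B$ defines
$$
\ev:H^{BM}_{2j+2\dim_\C B}(\cZ)\to H_{2j+k}(\B).
$$
We orient $\alpha$ so that the component of empty cycles gives $[P]$. We also use $\ev$, with values in $H_*(\B^r)$, for fiber products over $B$. There $\alpha$ is pulled back by a weighted sum $\sum k_iC_i$, with integers $k_i\ge1$ and total area at most $\Lambda$. These addition maps are proper.

\section{The RT Series in a Model}

As in [P], we use the moduli spaces of divisors, stable maps and stable pairs, with their standard obstruction theories, in the complex analytic category. Their virtual classes [BF] lie in Borel--Moore homology. We need Siebert's formula [S1] and virtual localization [GP] in a form that allows continuous bundles.

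Let $M$ be a closed subspace, with ideal $\mathcal I$, of a complex manifold or global quotient orbifold $W$. Call a continuous section $s$ of a complex vector bundle $V\to W$ {\em adapted} to $M$ if its components generate the ideal $\mathcal I\cdot C^0_W$. Write $e(s)\in H_*^{BM}(M)$ for its localized Euler class.

\begin{lemma}\label{adapted}
(a) The class $e(s)$ depends only on the complex space $M$ and on the rank and Chern classes of $(TW-V)|_M$.

(b) Suppose $M$ has a perfect obstruction theory with virtual tangent class $T$. Near any compact set there is an adapted section with $(TW-V)|_M=T$, and $e(s)=[M]^\vir$.

(c) If $\C^*$ acts on these data, then $s$ can be taken $S^1$-equivariant. Its restriction $s'$ to the fixed locus of $W$ is adapted to the fixed subspace of $M$, and the equivariant virtual class localizes to $e(s')/e(T^{\mathrm{mov}})$.
\end{lemma}

\begin{proof}
(a) Components of $W$ contained in $M$ contribute their ordinary Euler classes. On the blow-up of the other components along $M$, with exceptional divisor $E$, the section defines a nowhere zero bundle map $\cO(E)\to V$. So $e(s)$ is the push-forward of $c_{\mathrm{top}}(V/\cO(E))\cap[E]$. In terms of the Segre class,
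\begin{equation}\label{segre}
e(s)=\{c(V)\cap s(M,W)\}_{\dim W-\rk V}.
\end{equation}
The class $c(TW)\cap s(M,W)$ is independent of the embedding [F, 4.2.6].

(b) Tensor the obstruction theory with the soft sheaf of local rings $\cA=C^0_W/\mathcal IC^0_W$. Near a compact set, partitions of unity represent perfect $\cA$-complexes by complexes of finite projective modules, and morphisms out of them by chain maps. We obtain a chain map
$$
[E^{-1}\to E^0]\longrightarrow[\mathcal I/\mathcal I^2\otimes\cA\to\Omega_W\otimes\cA]
$$
that is bijective on $H^0$ and onto on $H^{-1}$. After adding an acyclic complex, $E^0\to\Omega_W\otimes\cA$ is onto. After cancelling its kernel against a summand of $E^{-1}$, it is bijective, and then $E^{-1}$ maps onto $\mathcal I/\mathcal I^2\otimes\cA$.

Extend $E^{-1}$ to a bundle $V^\vee$ near $M$, and lift this surjection to $\mathcal IC^0_W$. The lift is adapted by Nakayama's lemma. The intrinsic normal cone pulls back to $C_{M/W}\subset V|_M$. The virtual class is the intersection of this cone with the zero section, which is (\ref{segre}).

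(c) All the lifts above can be made equivariant by averaging. On the fixed locus, $s$ takes values in the invariant part of $V$ and generates the restricted ideal. Now apply Atiyah--Bott localization on $W$.
\end{proof}

Let $[\M_{A,d}]\in H_*^{BM}(\cZ)$ be the push-forward of the analytic virtual class of stable maps to the fibers of $\cX\to B$. For projective targets, the algebraic and symplectic virtual classes were compared in [S2]. In a model we can compare them by finding a holomorphic thickening. The regluing used for this is modeled on one in [P].

\begin{prop}\label{compare}
For any weights,
$$
\ev\big([\M_{A_1,d_1}]\times_B\dots\times_B[\M_{A_r,d_r}]\big)=RT_{A_1,d_1}\times_P\dots\times_PRT_{A_r,d_r}.
$$
\end{prop}

\begin{proof}
On both sides the classes for disconnected curves are exponentials, so we may assume that each factor parametrizes connected curves. We treat their disjoint union as a single curve.

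We first show that the analytic virtual class on the left can be replaced by the symplectic one. The analytic virtual class of $\Hom$ is the smooth pull-back of that of the moduli space, which is recovered by imposing the framing condition. It therefore suffices to compare the two $G$-equivariant classes on $\Hom$. We replace $\cG$ by a finite-dimensional approximation to its Borel construction. This is again a smooth quasi-projective variety with a projective family of nodal curves $\cC$. It remains to compare ordinary classes near a compact set $\tilde S\subset\Hom$ lying over $B_\R$.

Choose a section $\sigma$ of a very ample bundle on $\cC$ whose divisor $D$ contains no component of a fiber. Take $l$ so large that $H^1(f^*T(lD))=0$ for all $f\in\tilde S$, where $T$ is the vertical tangent bundle of $\cX$. Then
\begin{equation}\label{onto}
H^0\big(f^*T(lD)|_{lD}\big)\longrightarrow H^1(f^*T)
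\end{equation}
is onto. Add parameters for $\tilde S$. Over $W'$, the spaces on the left of (\ref{onto}) form a vector bundle, generated by finitely many sections $v_j$. The graphs of the maps $f|_{lD}$ form a closed subspace of the enlarged $\cC\times\cX$. It is finite over $W'$, hence Stein. So the $v_j$ extend, as sections of $\cO(lD)\boxtimes T$, to a Stein neighborhood of it.

Fix a small $\eta>0$, and put $\xi_e=\sum e_jv_j/\sigma^l$. For small $e$, reglue a neighborhood of the graphs in $\cC\times\cX$ over $\{\eta<|\sigma|<2\eta\}$ by the time one flow of $\xi_e$. This gives a holomorphic family of smooth fibrations over the curves. Let $\mathcal T$ be its space of holomorphic sections. The derivative in $e$ maps onto the obstruction space, by (\ref{onto}). Hence $\mathcal T$ is a complex manifold near $\tilde S$. By base change, the analytic virtual class of $\{e=0\}$ is the Euler class of $e$.

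On the other hand, the flow of $\chi(|\sigma|)\xi_e$, for a cutoff function $\chi$, trivializes the reglued family smoothly. It turns holomorphic sections into solutions of an equation $\db f=\nu_e$ with $\nu_0=0$. So $\mathcal T$ is also a thickening in the sense of Section 1. Its orientation is the complex one, because the linearization is complex linear. The two classes therefore agree.

The left side is thus the symplectic virtual class of tuples of $J_b$-holomorphic maps with $b=(y,x)$ real and $x=p(\sum k_iC_i)$, where the $C_i$ are the image cycles. Deform $J_b$ to $J_y$ through structures within $\sqrt\epsilon$ of $J_y$. The images remain $\epsilon$-cycles, so $p$ remains defined and the solution space remains compact. At the end the Cauchy--Riemann equation does not involve $x$, and the condition $x=p$ eliminates $x$. What is left is the fiber product over $P$.
\end{proof}

\section{The Taubes Series}

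Let $\cH_A$ be the Douady space of compact effective divisors of class $A$ in the fibers of a model. It has a perfect obstruction theory relative to $B$, with tangent complex $R\Gamma(\cO_C(C))$; compare [DKO]. Let $[\cH_A]$ be the push-forward of its virtual class to $\cZ$.

\begin{defn}
The {\em Gromov--Taubes class} of the family is
$$
Gr_A=\ev[\cH_A]\in H_{2d_A+k}(\B_A).
$$
\end{defn}

By construction it lies in the image of integral homology, and $Gr_0=[P]$. We will deduce its independence of the model from the comparison with Ruan--Tian invariants, as was done for Taubes' invariant in [IP]. For a decomposition $\lambda$, let $\cH_\lambda$ be the corresponding part of $\cH_{A_1}\times_B\dots\times_B\cH_{A_r}$, and let $Gr_\lambda$ be the corresponding part of $Gr_{A_1}\times_P\dots\times_PGr_{A_r}$.

In place of the generating functions of [IP] we use integrals over Hilbert schemes of points. Let $X$ be a complex surface with canonical bundle $K$ and line bundles $L_1,\dots,L_r$. Let $I_i$ be the ideal of $\xi_i\in X^{[n_i]}$, with $\xi_{r+1}=\emptyset$, and let $\tw$ be the standard character of $\C^*$. Write $\chi$ for the $K$-theory class of $R\Gamma$ or $R\Hom$ along $X$, and put
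\begin{eqnarray}
F&=&\sum_{i=1}^r\big(\cO-(I_i\otimes L_i\otimes\dots\otimes L_r)^\vee\big)\otimes(K\tw)^{1-i},\nonumber\\
T&=&\chi(F)-\chi(F,K\tw)-\chi(F,F)+\chi(F,F\otimes K\tw),\label{FTE}\\
E_i&=&\chi(L_i)-\chi(I_{i+1},I_i\otimes L_i).\nonumber
\end{eqnarray}
If $T=\sum T_w\tw^w$, set $e(T^{\mathrm{mov}})=\prod_{w\ne0}\sum_jc_j(T_w)\,w^{\rk T_w-j}$. Define
\begin{equation}\label{theta}
\Theta_\lambda(q)=\sum_{n_1,\dots,n_r\ge0}q^{\rk\chi(F)}\int_{X^{[n_1]}\times\dots\times X^{[n_r]}}\frac{\prod_ic_{n_i+n_{i+1}}(E_i)}{e(T^{\mathrm{mov}})}.
\end{equation}
When the surface and the bundles vary, these integrals are cohomology classes on the parameter space. The next lemma defines and evaluates them for almost complex fibers. It combines Voisin's construction [V] with the approach of Li [Li] and Rennemo [R] to the universality theorem of [EGL].

\begin{lemma}\label{universal}
For a compact family of closed almost complex four-manifolds with line bundles, each integral in (\ref{theta}) is $\prod_{w\neq0} w^{-\rk T_w}$ times a class that is, in each degree, a universal polynomial in the tautological classes.
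\end{lemma}

\begin{proof}
Let $n=\sum n_i$. For each parameter value and each $x\in X^n$, choose a complex structure near the points of $x$ that is close to the almost complex structure, and holomorphic structures on the $L_i$ there. These can be chosen continuously, by induction over the diagonals of $X^n$, starting with the smallest. Near each diagonal the structures are induced by charts and frames at the cluster points, normalized to first order, and such charts and frames can be interpolated convexly. If holomorphic structures are already given near a closed subset of the family, the same induction keeps them there.

For a complex surface $U$, let $Q_n(U)$ be the closure of the space of $n$ distinct ordered points in $\prod_{I\subset\{1,\dots,n\}}U^{[|I|]}$. It maps bimeromorphically onto $U^n$, and with degree $\prod n_i!$ onto $\prod U^{[n_i]}$. Apply this to the family of neighborhoods $U_x$ just chosen. Push the integrand forward fiberwise to $U_x^n$, restrict to the point $x$, integrate over $X^n$, and divide by $\prod n_i!$. This defines the integral, and gives the usual one if $X$ is complex. The terms $\chi(L)$ for line bundles $L$ are understood as index classes, and their Chern characters are tautological.

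On $Q_n(U)$ there are subschemes $\xi_I$, increasing with $I$. Let $\mathsf K_I$ be the total complex of the cube of restriction maps among the $\cO_{\xi_{I'}}$, $I'\subset I$. It is exact unless all the points indexed by $I$ coincide, and $\cO_{\xi_I}=\sum_{I'\subset I}\mathsf K_{I'}$ in $K$-theory. Apart from the stated factor and tautological classes, the integrand is therefore a series in the Chern characters of $\chi(\mathsf K_I\otimes L)$, $\chi(\mathsf K_I,L)$ and $\chi(\mathsf K_I,\mathsf K_{I'}\otimes L)$. Here $L$ is a monomial in $K$ and the $L_i$. These characters have natural lifts to cohomology supported on the diagonal of $I$, or of $I\cup I'$.

Each monomial determines a partition of $\{1,\dots,n\}$, the finest in which each of these sets lies in a block. The monomial is pulled back from the product of the spaces $Q$ of the blocks. Its push-forward is thus a product of classes supported on the small diagonals of the blocks. By the Thom isomorphism, each factor is a class on $U$ that is natural for families of isomorphisms of germs of $(U,L_i)$. Rescaling retracts the group of these germs onto $GL_2\times(\C^*)^r$. So each factor is a universal polynomial in $\kappa$, $c_2$ and the $c_1(L_i)$. Integrating over $X^n$ gives the lemma.
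\end{proof}

We may therefore regard $\Theta_\lambda(q)$ as a Laurent series with coefficients in $H^*(\B^r)$.

\begin{defn}
The {\em Taubes series} of the family in class $A\neq0$ is
$$
GT_A(q)=\sum_\lambda m_*\big(\Theta_\lambda(q)\cap Gr_\lambda\big),
$$
where $\lambda$ runs over the decompositions of $A$.
\end{defn}

By compactness only finitely many terms are nonzero. We will need one value of $\Theta_\lambda$. Put $z=2+q+q^{-1}$.

\begin{lemma}\label{degzero}
Suppose that $\kappa\cdot A_i=A_i\cdot A_j=0$ for all $i\ge2$ and all $j$; this includes the case $r=1$. Then the degree zero part of $\Theta_\lambda$ is $z^{g_A-1}$.
\end{lemma}

\begin{proof}
This part depends only on intersection numbers, so we may take $L_2,\dots,L_r$ trivial. Each coefficient is then a polynomial in $A_1^2$, $\kappa\cdot A_1$, $\kappa^2$ and $c_2$. By Zariski density we may assume that $X$ is projective and that $L_1=\cO(C)$ for a smooth very ample curve $C$. Use the sections $\sigma_i$ constructed in the next proof. They have no common zero unless $n_2=\dots=n_r=0$. In that case $\sigma_1$ cuts out $\mathrm{Sym}^{n_1}C$ transversally, and $T^{\mathrm{mov}}=-T_0^\vee\tw$ by Serre duality. The sum is
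$$
\sum_nq^{1-g_A+n}(-1)^n\chi_{\mathrm{top}}(\mathrm{Sym}^nC)=q^{1-g_A}(1+q)^{2g_A-2}.\qedhere
$$
\end{proof}

Let $Y\to B$ be the total space of the relative canonical bundle of $\cX$, with $\C^*$ scaling its fibers. This is a family of open Calabi--Yau threefolds. Let $\mathcal P_j$ be the relative moduli space of stable pairs $\cO_Y\to F$ with $\chi(F)=j$. Thus $F$ is pure of dimension one with compact support, and the cokernel has dimension zero.

Fix a compact set $S'\subset\cZ$ of cycles of class $A$ lying over $B_\R$, and a class $\gamma\in H^*_{S'}(\cZ)$. To apply Lemma \ref{adapted} we need embeddings. After adding parameters, $S'$ has a Stein neighborhood $\cH\subset\cH_A$, with universal curve $\cC$. As in Proposition \ref{model}, each thickening $l\cC$ is projective over $\cH$, after shrinking. So $Y|_{l\cC}$ embeds equivariantly in some $\cH\times\PP^c$.

A stable pair or stable map determines a divisor in $\cX$, namely the determinant divisor of the push-forward of $F$ or of $\cO_C$. The pairs are supported on $Y|_\cC$. Near any compact set, the maps factor through $Y|_{l\cC}$ for large $l$. Hence both moduli spaces embed in the product of $\cH$ with the corresponding moduli space for $\PP^c$. The latter is a projective scheme for pairs, and embeds equivariantly in a smooth global quotient for maps [GP, Appendix A]. So Lemma \ref{adapted} applies. In localized classes we set the equivariant parameter equal to 1.

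\begin{prop}\label{pairs}
The localized virtual classes of stable pairs satisfy
$$
\sum_jq^j\,\langle\gamma,[\mathcal P_j]^{\mathrm{loc}}\rangle=\sum_\lambda\langle m^*\gamma\cup\Theta_\lambda(q),[\cH_\lambda]\rangle ,
$$
where $m(D_1,\dots,D_r)=\sum iD_i$.
\end{prop}

\begin{proof}
We adapt the description of nested Hilbert schemes given by Gholampour and Thomas [GT].

A family of fixed pairs decomposes into weight spaces $F=\bigoplus F_i\otimes(K\tw)^{1-i}$. The section and the fiber coordinate give a chain $\cO\to F_1\to\dots\to F_r$ on $\cX$, in which each $\cO\to F_i$ is a stable pair. By [PT, Appendix B], a family of pairs on a surface is equivalent to a family of divisors $C_i$ with finite subschemes $\xi_i\subset C_i$. The complex $\cO\to F_i$ is dual to $\mathcal E_i=I_i(C_i)$. Dualizing the chain gives
$$
\cO=\mathcal E_{r+1}\to\mathcal E_r\to\dots\to\mathcal E_1 .
$$
These maps extend to the double duals, so $D_i=C_i-C_{i+1}$ is effective. Put $L_i=\cO(D_i)$. The fixed space is then the union, over $\lambda$ and the $n_i$, of the subspaces of
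\begin{equation}\label{ambient}
\cH_\lambda\times_B(\cX/B)^{[n_1]}\times_B\dots\times_B(\cX/B)^{[n_r]}
\end{equation}
on which all the composites $\sigma_i:I_{i+1}\to\cO\to L_i\to L_i|_{\xi_i}$ vanish.

The relative virtual tangent class is $\chi_Y(F)+\chi_Y(F,\cO)-\chi_Y(F,F)$. The Koszul resolution of the zero section identifies it with $T$ in (\ref{FTE}). Substituting $F_i=\cO-\mathcal E_i^\vee$, its invariant part is
\begin{equation}\label{fixed}
T_0=\sum_i\big(\chi(\mathcal E_{i+1},\mathcal E_i)-\chi(\mathcal E_i,\mathcal E_i)\big)
=\sum_i\big(\chi(\cO_{D_i}(D_i))+T_{X^{[n_i]}}-E_i\big).
\end{equation}
The differences here have compact support, since all the sheaves are trivialized away from the curve and the points.

The map $\sigma_i$ is a section of $H^0$ of $R\Hom(I_{i+1},L_i|_{\xi_i})$, which is perfect in degrees 0 and 1. Its $H^1$ is $\mathrm{Ext}^2(\cO_{\xi_{i+1}},L_i|_{\xi_i})$, a quotient of the vector bundle $N_i=\mathrm{Ext}^2(\cO_{\xi_{i+1}},L_i)$. Over the sheaf $\cA$ of the space (\ref{ambient}), represent the complex as $G^0\to G^1$, and lift the quotient map to $G^1$. Then $\ker(G^0\oplus N_i\to G^1)$ is a vector bundle of class $E_i$ and rank $n_i+n_{i+1}$, and $(\sigma_i,0)$ is a section of it.

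The relevant part of $\cH_\lambda$ is finite over $\cH$, so it embeds in some $B\times\C^c$. By Lemma \ref{adapted}(b) it has an adapted section. That section, together with lifts of the $\sigma_i$, is adapted to the fixed space. By (\ref{fixed}) and Lemma \ref{adapted}(a), its Euler class is the class $e(s')$ of Lemma \ref{adapted}(c). Hence the localized virtual class is $\prod e(\sigma_i)/e(T^{\mathrm{mov}})$ capped with the pull-back of $[\cH_\lambda]^\vir$ to (\ref{ambient}).

It remains to integrate over the Hilbert schemes. Because of $\gamma$, we need the result only over $m^{-1}(S')$. There the surfaces are open subsets of the closed manifolds $(X_y,J_b)$, and the $L_i$ extend trivially. Make the choices in Lemma \ref{universal} so that they agree with the given structures near the curves. The $\sigma_i$ are still defined, and all their common zeros consist of subschemes of the curves. So the localized integral equals the integral in (\ref{theta}).
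\end{proof}

\section{Equivalence of the Invariants}

We use the following case of Pardon's theorem [P, Theorem 1.7]. Let $Y'\to B'$ be a holomorphic family of threefolds, not necessarily compact, with trivial canonical bundles. Let $\gamma'$ be a compactly supported cohomology class on its relative space of compact 1-cycles. Then $\sum_j q^j\langle\gamma',[\mathcal P_j]^\vir\rangle$ is a rational function of $q$. Under $-q=e^{iu}$ it becomes the series $\sum u^{-2\chi(\cO_C)}\langle\gamma',[\M]^\vir\rangle$ formed from stable maps with no contracted connected component.

Under this substitution $z=u^2+O(u^4)$. For a rational function $\phi(q)$ write
$$
\{\phi\}_j=\lim_{q\to-1}z^{-j}\phi(q).
$$

\begin{prop}\label{local}
Let $\gamma\in H^*_{S'}(\cZ)$ be as in Section 4, of degree $2d+2\dim_\C B$. Then
$$
\langle\gamma,[\M_{A,d}]\rangle=\Big\{\sum_\lambda\langle m^*\gamma\cup\Theta_\lambda(q),[\cH_\lambda]\rangle\Big\}_{d+\kappa\cdot A}.
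$$
In particular, the sum is rational and the limit exists.
\end{prop}

\begin{proof}
The space $\cZ$ is the fixed locus of the circle action on the cycle space of $Y$. By the localization theorem, the product of $\gamma$ with a high power of the equivariant parameter extends to a compactly supported equivariant class. Its pairing with an equivariant virtual class is an ordinary pairing for the family $K_{\cX/B}\boxtimes\cO(1)$ over some $B\times\PP^l$. Pardon's theorem applies to that family. So the localized series of stable pairs and stable maps agree when paired with $\gamma$. The first is given by Proposition \ref{pairs}.

The fixed stable maps are the maps to $\cX$. By Lemma \ref{adapted}, those of index $d'$ contribute their usual virtual class capped with $c(-R\Gamma(f^*K))$. They are weighted by $u^{2(d'+\kappa\cdot A)}$. For degree reasons, the pairing with $\gamma$ vanishes if $d'<d$, and is $\langle\gamma,[\M_{A,d}]\rangle$ if $d'=d$. Comparing the coefficients of $u^{2(d+\kappa\cdot A)}$ gives the formula.
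\end{proof}

In a model, the divisors $D_1,\dots,D_r$ lie in a common surface that depends on all of them. The last step is to show that they can be counted independently.

\begin{lemma}\label{product}
Consider a product over $B$ whose factors have the form $[\M_{A,d}]$ or $[\cH_A]$. For any weights, its image under $\ev$ is the product over $P$ of the corresponding classes $RT_{A,d}$ and $Gr_A$.
\end{lemma}

\begin{proof}
We may omit factors with $A=0$. Only finitely many areas occur, and we use induction on the areas of the factors $[\cH_A]$, listed in decreasing order and compared lexicographically. If there are no such factors, the statement is Proposition \ref{compare}.

Otherwise write the product as $[\cH_A]\times_B\zeta$, and let $\bar\zeta$ be the product over $P$ corresponding to $\zeta$. For a cohomology class $a$, the functional $\theta\mapsto\langle a,\ev(\theta\times_B\zeta)\rangle$ is pairing with a class $\gamma$ supported on a compact set over $B_\R$. Indeed, $\gamma$ is obtained from $\alpha\cup a$ and the Thom class of the diagonal of $B$ by slant product with $\zeta$. Apply Proposition \ref{local} with $d=d_A$, so that $d+\kappa\cdot A=g_A-1$. In the term with $r=1$ only the degree zero part of $\Theta_\lambda$ contributes, and Lemma \ref{degzero} gives
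$$
\ev([\M_{A,d_A}]\times_B\zeta)=\ev([\cH_A]\times_B\zeta)+
\Big\{\sum_{\lambda:\,r\ge2}(m\times1)_*\big(\Theta_\lambda\cap\ev([\cH_\lambda]\times_B\zeta)\big)\Big\}_{g_A-1}.
$$
Here we take the part of the sum that has the same degree as the left side.

When $r\ge2$, every $A_i$ has smaller area than $A$. So the inductive hypothesis applies to the left side and to the last term. If there are no other factors and the weight is 1, we obtain
\begin{equation}\label{recursion}
Gr_A=RT_{A,d_A}-\Big\{\sum_{\lambda:\,r\ge2}m_*\big(\Theta_\lambda(q)\cap Gr_\lambda\big)\Big\}_{g_A-1}
\qquad\mbox{in }H_{2d_A+k}(\B_A).
\end{equation}
In general, $\ev([\cH_A]\times_B\zeta)$ is the product of the right side of (\ref{recursion}) with $\bar\zeta$. This is $Gr_A\times_P\bar\zeta$.
\end{proof}

Now take $\gamma=\alpha\cup a$, with $a\in H^{2d+k}(\B_A)$, in Proposition \ref{local}, and use Lemma \ref{product} on both sides. This proves part (a) of the following theorem. Part (b) follows from (\ref{recursion}) by induction on area.

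\begin{theorem}\label{main}
Let $\X\to P$ be a polarized family of closed symplectic four-manifolds.

(a) For every $A\ne0$ and every integer $d$, the part of $GT_A(q)$ in $H_{2d+k}(\B_A)$ is a rational function of $q$, and in that degree
$$
RT_{A,d}=\lim_{q\to-1}\,(2+q+q^{-1})^{-d-\kappa\cdot A}\ GT_A(q).
$$

(b) The Gromov--Taubes classes are computed from the Ruan--Tian invariants with $\delta=0$ by the universal recursion (\ref{recursion}). Hence they are integral classes that, modulo torsion, are independent of the model and depend only on the deformation class of the polarized family.

In particular, each of the collections $\{Gr_A\}$, $\{RT_{A,d_A}\}$ and $\{RT_{A,d}\}$ determines the other two.
\end{theorem}

We finish by checking that $Gr_A$ extends Taubes' count. By {\em constraints} we mean a collection of generic cycles in $\X$, which the curves are required to meet, of total codimension $2d_A+k$ in the space of curves. They define a class $a\in H^{2d_A+k}(\B_A)$. It vanishes on any family of curves none of which meets all the constraints.

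\begin{prop}
Let $J$ be generic.

(a) If every constrained $J$-holomorphic cycle of class $A$ is reduced, then $\langle a,Gr_A\rangle$ is the signed number of constrained embedded curves in the fibers.

(b) If $P$ is a point and $A\cdot E\ge-1$ for every exceptional class $E$, then $\langle a,Gr_A\rangle$ is Taubes' invariant.
\end{prop}

\begin{proof}
Use a model for a real-analytic structure close to $J$, with $\epsilon$ small. By compactness and Lemma \ref{product}, a decomposition $\lambda$ contributes to $\langle a,GT_A\rangle$ only if there are $J$-holomorphic cycles $D_i$ in the classes $A_i$ such that $\sum iD_i$ meets the constraints. Call such a decomposition {\em realized}.

(a) No decomposition with $r\ge2$ is realized, so $\langle a,Gr_A\rangle=\langle a,RT_{A,d_A}\rangle$. Nodal stable maps with reduced image have images in codimension at least two, so they miss the constraints. The remaining maps are regular, and they are embeddings by the adjunction formula.

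(b) By [T], each constrained cycle is a disjoint union of embedded curves, in which only tori of square zero occur with multiplicity. Therefore a realized $\lambda$ satisfies the hypothesis of Lemma \ref{degzero}, and each $A_i$ again has $A_i\cdot E\ge-1$. Also $d_{A_1}=d_A$, and $d_{A_i}=0$ for $i\ge2$. Theorem \ref{main} becomes
\begin{equation}\label{ip}
\langle a,RT_{A,d_A}\rangle=\sum_{\lambda\ \mathrm{realized}}\langle a,Gr_{A_1}\rangle\prod_{i\ge2}\langle1,Gr_{A_i}\rangle .
\end{equation}

Taubes' invariants satisfy the same identity. To see this, let $f_C(t)$ be the series of Taubes' weights for the multiples of a torus $C$. It is a product of powers of $f(t)$, $f(t^2)$ and $f(t^4)$, with $f(t)=(1-t)^{-1}$. By [IP, Proposition 4.4], applied with $F=\exp$, the possibly disconnected covers of $C$ contribute to the Ruan--Tian series the same product with $f$ replaced by
$$
\exp\sum_{l\geq1}\frac{t^l}{l}\sum_{j|l}j\ =\ \prod_{i\ge1}(1-t^i)^{-1}.
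$$
So they contribute $\prod_{i\ge1}f_C(t^i)$. All other components are counted once, with their signs, in both theories. Multiplying over components gives (\ref{ip}) with Taubes' invariants on the right. Induction on area now proves (b).
\end{proof}

Thus over a point, and for $\delta=0$, the decompositions with $r\ge2$ account for the product $\prod_if_C(t^i)$, which is what the M\"obius function inverts in [IP]. In families they involve multiple curves of every genus, weighted by the series $\Theta_\lambda$.

\end{document}
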